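# Base-two primitive actions of finite simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a nonabelian finite simple group and let $H$ be a maximal subgroup. For all but finitely many $G$, we determine exactly when $H\cap H^x=1$ for some $x\in G$. This solves Saxl's base-two problem for simple groups, up to finitely many exceptions. The critical subgroups are the centralisers of involutions inverting a maximal torus, and their analogues in characteristic $2$. In odd characteristic they always give base size $2$. In characteristic $2$ the answer depends on the rational form of $H$, and we obtain it using geometric invariant theory.

## 1. Introduction

Let $G$ be a finite primitive permutation group with point stabiliser $H$. The *base size* $b(G,H)$ is the least number of conjugates of $H$ with trivial intersection. The following problem goes back to Saxl in the 1990s.

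**Problem.** *Classify the finite primitive groups with $b(G,H)=2$.*

If $b(G,H)=2$ then $H$ has a regular orbit on $G/H$, so $|H|^2<|G|$. We show that for simple groups this condition is also sufficient, outside a short list of families.

For a group of Lie type over $\mathbb F_q$ of characteristic $p$, write $G=O^{p'}(\bar G^F)$, where $\bar G$ is a simple algebraic group of adjoint type and $F$ is a Steinberg endomorphism. If $G$ is classical with an $n$-dimensional natural module, then $N_m$ denotes the stabiliser of a nondegenerate $m$-space with $m\le n/2$.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $G$ be a nonabelian finite simple group with $|G|>C$, and let $H$ be a maximal subgroup. Then $b(G,H)=2$ if and only if $|H|^2<|G|$ and $(G,H)$ is not in Table 1, up to automorphisms of $G$.*

| | $G$ | Type of $H$ | Conditions |
|---|---|---|---|
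| 1 | $A_n$ | $S_a\wr S_b$, $n=ab$ | $a=2$ or $b\le a+1$ |
| 2 | Lie type | $G\cap\bar G^\sigma$ | $\sigma$ a Steinberg endomorphism, $\sigma^2=F$ |
| 3 | ${\rm L}_2(q)$ | $D_{2(q+1)}$ | $q$ even |
| 4 | ${\rm L}_n^\varepsilon(q)$ | ${\rm GL}^\varepsilon_{n/2}(q)\wr S_2$, ${\rm GL}_{n/2}(q^2)$ | $n\ge4$ |
| 5 | ${\rm U}_n(q)$ | $N_m$ | |
| 6 | ${\rm PSp}_6(q)$ | ${\rm Sp}_2(q)\wr S_3$, ${\rm Sp}_2(q^3)$ | |
| 7 | ${\rm P\Omega}_n^\varepsilon(q)$ | $N_m$ | $n\ge 2m+2$, and neither (a) nor (b) holds |
| 8 | $\Omega_{2m}^+(q)$ | ${\rm O}_m^-(q)\wr S_2$ | $q$ even |
| 9 | $\Omega_{2m}^\varepsilon(q)$ | ${\rm O}_m^\varepsilon(q^2)$ | $q$ even |
| 10 | ${}^3D_4(q)$ | $G_2(q)$ | |
| 11 | $E_6^\varepsilon(q)$ | ${\rm L}_2(q)\times{\rm L}_6^\varepsilon(q)$ | |
| 12 | $E_7(q)$ | ${\rm U}_8(q).2$ | $q$ even |

*Table 1. The families in Theorem 1.*

The two cases excluded from row 7 are:

- (a) $q=3$, $n=2m+2$ and $\varepsilon=(-1)^{m+1}$;
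- (b) $q=2$, $n=2m+2$, $\varepsilon=+$ and the $m$-space has plus type.

Burness and Thomas [BT2] proved that row 3 is the only infinite family of normalisers of maximal tori with base size greater than $2$. The same is true for a much larger class of subgroups.

**Corollary 2.** *Apart from row 3 and finitely many further pairs, $b(G,H)=2$ whenever $H$ is a maximal subgroup of a nonabelian finite simple group $G$ with $|H|\le|G|^{3/7}$. The exponent $3/7$ is best possible.*

Together with Theorem 1, the next result gives the exact base size of the non-standard, non-parabolic actions of large simple groups of Lie type. As in [BGS3], the *subspace actions* include those equivalent to an action of an isomorphic classical group on subspaces.

**Corollary 3.** *Let $G$ be a sufficiently large simple group of Lie type and let $H$ be a non-parabolic maximal subgroup that does not define a subspace action. Then $b(G,H)\le4$. Equality holds if and only if, up to automorphisms, $(G,H)$ has type*
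$$({\rm L}_6^\varepsilon(q),{\rm Sp}_6(q)),\quad (\Omega_7(q),G_2(q)),\quad ({\rm Sp}_6(q),G_2(q)),\quad (E_6^\varepsilon(q),F_4(q))\quad\text{or}\quad(F_4(q),B_4(q)).$$

**Remark 1.** We do not compute $C$, and we do not treat almost simple groups that are not simple. The lower bounds in rows 8, 9 and 12 are proved for every even $q$.

Several cases of Theorem 1 were already known. Alternating groups are handled in [BGS1, MS], and Aschbacher's collection $\mathcal S$ in [BGS2] (see also [BW]). Soluble stabilisers are treated in [B2], imprimitive subgroups of linear groups in [J], and many subgroups of exceptional groups in [BT1]. The closest earlier work is the study of base sizes for algebraic groups by Burness, Guralnick and Saxl [BGS3]. In bounded rank and over large fields, it settles an action whenever the generic two-point stabiliser in $\bar G$ is trivial or infinite.

The main difficulty lies in the cases where this stabiliser is finite and nontrivial, and here fixed point ratio estimates are ineffective. For $p$ odd, $H$ is an involution centraliser, and we construct a base from a maximal torus of odd order (Section 3). For $p=2$ we construct bases for some rational forms of $H$. For the others, we show that the equivalence class of a two-point configuration always has a symmetry, which forces a nontrivial stabiliser (Section 4). This uses Kempf's rationality theorem and specialisation from characteristic $0$. Sections 5 and 6 complete the proof for classical and exceptional groups.

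**Notation.** We follow [KL] for simple groups and for Aschbacher's collections $\mathcal C_1,\dots,\mathcal C_8,\mathcal S$. We assume $n\ge3,4,7$ for unitary, symplectic and orthogonal groups, respectively. The $2$-part of an integer $a$ is $a_2$.

## 2. Preliminaries

For $G=A_n$, Theorem 1 follows from [BGS1] if $H$ is primitive and from [MS, Theorems 1.1 and 1.2] if $H$ is imprimitive. If $H$ is intransitive then $|H|^2>|G|$. So from now on $G$ is of Lie type.

Let $k=\bar{\mathbb F}_p$, let $r$ be the rank of $\bar G$, and put $d=|\bar G^F:G|\le r+1$. We call $G$ *large* if its order exceeds a suitable absolute constant. There are then two ranges to consider: $r$ large with $q$ arbitrary, and $r$ bounded with $q$ large. In the second range, implied constants may depend on $r$. Maximal parabolic subgroups of large groups satisfy $|H|^2>|G|$, so we ignore them.

Put $Q=\sqrt q$ for Suzuki and Ree groups, and $Q=q$ otherwise. A connected $F$-stable group $D$ satisfies
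$$(Q-1)^{\dim D}\le|D^F|\le(Q+1)^{\dim D},\tag{1}$$
and $p$ divides $|D^F|$ unless $D$ is a torus. If $Q=q$ and $D^F=1$, then $D$ is a split torus, possibly trivial.

### 2.1. Probabilistic methods

Let the $x_i$ represent the classes of elements of prime order in $G$, and put
$$\widehat{\mathcal Q}_c=\sum_i\frac{|x_i^G\cap H|^c}{|x_i^G|^{c-1}}.$$
Liebeck and Shalev [LSh1] observed that $\widehat{\mathcal Q}_c<1$ implies $b(G,H)\le c$. Suppose a family of classes, each of size at least $B$, contains at most $A$ elements of $H$ in total. Then it contributes at most $A^2/B$ to $\widehat{\mathcal Q}_2$. In particular, $b(G,H)=2$ if $|H|$ is bounded and $G$ is large.

### 2.2. Algebraic groups

We use the following part of [BGS3, Theorems 5 and 7].

**Theorem 2.1.** *Let $\bar M$ be a positive-dimensional non-parabolic maximal closed subgroup of $\bar G$, irreducible on the natural module if $\bar G$ is classical. Then two generic conjugates of $\bar M$ intersect trivially, except possibly in the following cases.*

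1. *$\bar G$ is classical and $\bar M$ is the stabiliser of a form, or of a decomposition into two summands.*
2. *$\bar M$ is ${\rm Sp}_2\wr S_3$ in type $C_3$, or $G_2$ in type $B_3$ or $C_3$, or a triality image of a reducible subgroup in type $D_4$.*
3. *$\bar G$ is exceptional, and either $2\dim\bar M>\dim\bar G$ or $(\bar G,\bar M^0)$ is one of*
$$(E_8,D_8),\ (E_8,F_4),\ (E_7,A_7),\ (E_6,A_1A_5),\ (E_6,C_4),\ (F_4,A_1C_3),\ (G_2,A_1\tilde A_1).$$

The pair $(E_8,F_4)$, with $p=3$, was found later [CST]. We treat all the displayed pairs directly, in every characteristic.

**Lemma 2.2.** *Suppose $r$ is bounded, $q$ is large and $Q=q$.*

1. *Suppose $H\le\bar M$, where $\bar M$ is a Levi subgroup or a positive-dimensional maximal closed subgroup. If $c$ generic conjugates of $\bar M$ intersect trivially, then $b(G,H)\le c$.*
2. *Suppose $H=G\cap\bar H$, where $\bar H$ is closed and $F$-stable. If any $c$ conjugates of $\bar H$ have infinite intersection, then $b(G,H)>c$.*

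*Proof.* The groups $\bar M$ in (1) are defined by boundedly many equations of bounded degree. This is clear for Levi subgroups. If $\bar M$ is maximal and $p$ is large, then $\bar G$ is irreducible on its Lie algebra, so $\bar M$ is the stabiliser of the subspace ${\rm Lie}(\bar M)$. For each remaining prime there are finitely many classes of such $\bar M$ [LS2, Corollary 3].

Hence the tuples $(g_i)$ with $\bigcap\bar M^{g_i}\ne1$ lie in a proper subvariety of $\bar G^c$ of bounded degree. This contains only $O(q^{c\dim\bar G-1})$ points of $G^c$, which proves the first part. The second part follows from the lower bound in equation (1), since $d$ is bounded. ∎

Let $L$ be a split connected reductive group over $\mathbb Z$, with maximal torus $T$ and root system $\Phi$. Given a homomorphism $\pi:\mathbb Z\Phi\to\mathbb Z/2$, let $K_\pi$ be the reductive subgroup generated by $T$ and the root subgroups with $\pi(\alpha)=0$. We call it a *parity subgroup*. Over $\mathbb C$ it is the connected centraliser of an element $s\in T$ with $\alpha(s)=(-1)^{\pi(\alpha)}$.

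**Lemma 2.3.** *Let $K_1,K_2$ be parity subgroups of $L$. Over any algebraically closed field, every $g\in L$ satisfies*
$$2\dim(K_1\cap K_2^g)\ge\dim K_1+\dim K_2-\dim L+{\rm rank}\,L.$$

*Proof.* These intersections are the fibres of a group scheme over the irreducible scheme $L$. By upper semicontinuity of fibre dimension, we may work over $\mathbb C$.

Let $\mathfrak l=\mathfrak k_i\oplus\mathfrak p_i$ be the eigenspace decompositions of the involutions $\theta_1,\theta_2$ attached to $K_1,K_2^g$. The fixed space of $\theta_1\theta_2$ is $(\mathfrak k_1\cap\mathfrak k_2)\oplus(\mathfrak p_1\cap\mathfrak p_2)$, and it has dimension at least ${\rm rank}\,L$. The result follows because $\mathfrak p_1\cap\mathfrak p_2=(\mathfrak k_1+\mathfrak k_2)^\perp$ for a nondegenerate invariant form. ∎

### 2.3. Subfield subgroups

**Proposition 2.4.** *Let $G$ be large and let $H=G\cap\bar G^\sigma$, where $\sigma^\ell=F$ for a prime $\ell$.*

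1. *If $r$ is bounded, then $b(G,H)=2$ for $\ell\ge3$, and $b(G,H)\le3$ for $\ell=2$.*
2. *If $\ell=2$, then $b(G,H)\ge3$.*

*Proof.* Suppose $r$ is bounded. The group $H$ meets $O(Q^{r/\ell})$ classes of $\bar G$. A nontrivial class has dimension $e\ge2r$ and contains $O(Q^{e/\ell})$ elements of $H$, while each $G$-class inside it has size $\gg Q^e$. Thus $\widehat{\mathcal Q}_2=O(Q^{-r/3})$ if $\ell\ge3$, and $\widehat{\mathcal Q}_3=O(Q^{-r/2})$ if $\ell=2$.

Now let $\ell=2$ and suppose $H\cap H^g=1$. Put $y=(g^\sigma)^{-1}g$. Then $y^\sigma=y^{-1}$ and $H\cap H^g=C_H(y)$. So $D=C_{\bar G}(y)^0$ is $\sigma$-stable, $\dim D\ge r$ and $D^\sigma\cap G=1$. In particular $D$ is a maximal torus, $y\in D$ is regular, and $|D^\sigma|\le d$.

By (1), applied to $\sigma$, the rank is large and $q=4$. Hence $d$ is bounded. On the character group of $D$ we have $\sigma=2w$ with $w$ of finite order. The order of $D^\sigma$ is the product of the numbers $\Phi_j(2)$, taken over the cyclotomic factors $\Phi_j$ of the characteristic polynomial of $w$. So $w$ has bounded order, and therefore so does $y$. This is impossible for a regular semisimple element in large rank. ∎

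## 3. Involution centralisers

In this section $p$ is odd and $G$ is large.

**Lemma 3.1.** *There is an $F$-stable maximal torus $\bar T$ such that $\bar T\cap G$ has odd order and contains an element $y$ with $C_{\bar G}(y)=\bar T$.*

*Proof.* Let $\eta=\pm1$ satisfy $q\equiv\eta\pmod4$, and take $\bar T$ from Table 2. Each listed order is odd.

| $G$ | Order of $\bar T\cap G$ | Conditions |
|---|---|---|
| ${\rm L}_n^\varepsilon(q)$ | $(q^n-\varepsilon^n)/(d(q-\varepsilon))$ | $n_2<(q-\varepsilon)_2$ |
| | $(q^{n-1}-\varepsilon)/d$ | $n_2\ge(q-\varepsilon)_2$ |
| ${\rm PSp}_{2r}(q)$, $\Omega_{2r+1}(q)$, $E_7(q)$ | $(q^r+\eta^r)/2$ | |
| ${\rm P\Omega}_{2r}^\varepsilon(q)$ | $(q^r-\varepsilon)/2$ | $\eta^r=-\varepsilon$ |
| | $(q^{r-1}+\eta^{r-1})(q+\eta)/4$ | $\eta^r=\varepsilon$ |
| $E_8(q)$ | $\Phi_{30}(q)$ | |
| $E_6^\varepsilon(q)$ | $(q^6+\varepsilon q^3+1)/d$ | |
| $F_4(q)$, ${}^3D_4(q)$ | $q^4-q^2+1$ | |
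| $G_2(q)$ | $q^2-q+1$ | |
| ${}^2G_2(q)$ | $q+\sqrt{3q}+1$ | |

*Table 2. Maximal tori of odd order.*

If $r$ is bounded, only $O(Q^{r-1})$ elements of $\bar T^F$ are fixed by a nontrivial element of the Weyl group. Any other $y\in\bar T\cap G$ will do.

If $r$ is large, take $y$ of prime order in the large cyclic factor of the torus, using a primitive prime divisor. Its eigenvalues on the natural module are distinct, except that $1$ may occur twice in type $D$. So $y$ is regular. Its order is coprime to that of the fundamental group, so its centraliser is connected. ∎

**Theorem 3.2.** *Let $\theta$ be an involutory automorphism of $\bar G$ that commutes with $F$ and inverts a maximal torus. Then $b(G,C_G(\theta))=2$.*

*Proof.* Take $\bar T$ and $y$ from Lemma 3.1. The automorphisms of $\bar G$ inverting $\bar T$ form an $F$-stable coset of $\bar T$, and each is $\bar G$-conjugate to $\theta$. By the Lang–Steinberg theorem, one of them commutes with $F$. Since $\bar G^F=G\bar T^F$, one of them has the form $\theta g$ with $g\in G$. We claim that $\theta g$ is $G$-conjugate to $\theta$.

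Let $\tilde G$ be the simply connected cover, and lift $g$ to $\tilde g\in\tilde G^F$. In $\tilde G\rtimes\langle\theta\rangle$, the element $\theta\tilde g$ is $\tilde G$-conjugate to $\theta\zeta$ for some central $\zeta$. Now $\zeta$ is a square in a maximal torus inverted by $\theta$, so $\theta\zeta$ is conjugate to $\theta$. The centraliser $C_{\tilde G}(\theta)$ is connected [St, Theorem 8.1]. Hence $\theta\tilde g$ and $\theta$ are $\tilde G^F$-conjugate, as claimed.

We may therefore assume that $\theta$ inverts $\bar T$. Put $H=C_G(\theta)$. Since $\theta\theta^y=y^2$ generates $\langle y\rangle$, we get $H\cap H^y=C_{\bar T\cap G}(\theta)=1$. ∎

The theorem applies to the following subgroups, for every rational form:

- type ${\rm O}_n$ in ${\rm L}_n^\varepsilon(q)$, and type ${\rm GL}_{n/2}^\pm$ in ${\rm PSp}_n(q)$;
- in orthogonal groups, the stabiliser of an orthogonal decomposition over $k$ into two nondegenerate spaces whose dimensions differ by at most $1$;
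- $D_8<E_8$, $A_7<E_7$, $C_4<E_6$, $A_1C_3<F_4$, $A_1\tilde A_1<G_2$ and $A_1^4<D_4$.

## 4. Characteristic two

### 4.1. An obstruction

We begin with a lemma over $\mathbb C$. The use of the alcove in its proof is familiar from the theory of almost commuting pairs [BFM].

**Lemma 4.1.** *Let $L$ be a connected reductive complex group whose derived group is simply connected and simply laced. Let $\zeta\in Z(L)$ with $\zeta^2=1$. Suppose $s_1,s_2\in L$ have central squares and each $s_i$ is conjugate to $s_i\zeta$. Then $(t_1,t_2)$ is conjugate to $(t_1\zeta,t_2\zeta)$ for a dense set of pairs in $s_1^L\times s_2^L$.*

*Proof.* As $\zeta$ is a commutator, we may assume $L$ is semisimple. After conjugation, $s_i=\exp(2\pi\sqrt{-1}\,v_i)$ for a unique point $v_i$ of the closed fundamental alcove. Multiplication by $\zeta$ induces a symmetry $v\mapsto wv+\varpi$ of the alcove, where $w$ is in the Weyl group, $w^2=1$ and $\exp(2\pi\sqrt{-1}\,\varpi)=\zeta$. This symmetry fixes $v_1$ and $v_2$.

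Write $w$ as a product of reflections in mutually orthogonal roots $\alpha_j$. Then
$$\varpi=v_i-wv_i=\sum_j\alpha_j(v_i)\alpha_j^\vee .$$
It follows that $\alpha_j(s_1)=\alpha_j(s_2)=\pm1$ and $\zeta=\prod_{j\in J}\alpha_j^\vee(-1)$, where $J=\{j:\alpha_j(s_1)=-1\}$. On each of the commuting root subgroups ${\rm SL}_2$ indexed by $J$, both $s_i$ act as ${\rm diag}(1,-1)$. Let $D$ be the product of their subgroups ${\rm SO}_2$. Then $D$ is a torus that contains $\zeta$ and is inverted by $s_1$ and $s_2$.

Let $C=C_L(D)$, and let $\mathfrak n$ be the sum of the nonzero weight spaces of $D$ on $\mathfrak l$. Replacing $s_2$ by a generic $D$-conjugate, we may assume that $s_1s_2$ fixes no nonzero vector of $\mathfrak n$. Consider
$$L\times C\times C\to s_1^L\times s_2^L,\qquad(g,c_1,c_2)\mapsto(s_1^{c_1g},s_2^{c_2g}).$$
In the notation of Lemma 2.3, the cokernel of its differential at the identity is $\mathfrak l/(\mathfrak k_1+\mathfrak k_2+\mathfrak c)$. This is dual to $\mathfrak p_1\cap\mathfrak p_2\cap\mathfrak n=0$, so the map is dominant. Both members of a pair in its image invert $D^g$, so conjugation by a square root of $\zeta$ in $D^g$ multiplies both by $\zeta$. ∎

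For the rest of this section $p=2$. Let $\bar G$ have type $E_7$, or type $D_m$ with $m\ge4$ even, and let $F$ be untwisted. The simply connected cover is bijective on $k$-points, so in this subsection we take $\bar G$ to be the simply connected Chevalley group, with split maximal torus $T$.

Let $K$ be the parity subgroup given by the heights of roots. It has type $A_7$ or $D_{m/2}D_{m/2}$. Put $X=\bar G/K$, an affine variety. The group $A=N_{\bar G}(K)/K$ is elementary abelian of order $2$ or $4$. It acts freely on $X$ on the right, commuting with $\bar G$ and $F$.

Over $\mathbb C$, the group $K$ is the centraliser of an element $s$ with central square. There $X$ is the conjugacy class of $s$, and $A$ acts by multiplication by central elements.

**Proposition 4.2.** *Let $a\in A$ and let $x=(x_1,x_2)\in X^2$ satisfy $F(x)=xa$. Suppose the identity component $S$ of the stabiliser of $x$ is a split torus. Then $xa\in\bar Gx$.*

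*Proof.* The map $u\mapsto F(u)a$ gives $X^2$ an $\mathbb F_q$-structure, compatible with the action of $\bar G$, for which $x$ is rational. Put $M=C_{\bar G}(S)$.

*Step 1. Degeneration to a closed orbit.*

Among the rational cocharacters $\lambda$ of $M$ for which $y=(y_1,y_2)=\lim_{t\to0}\lambda(t)x$ exists, choose one with $L=C_M(\lambda)$ minimal. Then $F(y)=ya$. Conjugating by an element of $G$, we may assume that $T$ contains $S$ and the image of $\lambda$.

The stabiliser of $y_i$ has maximal rank and contains $S$ and the image of $\lambda$, so it contains a maximal torus of $L$. Therefore $Z(L)^0$ fixes $y_i$, and $Ly_i$ contains a $T$-fixed point $n_iK$. We may take $n_i\in N_{\bar G}(T)$ to be defined over $\mathbb Z$. The stabiliser $K_i$ of $n_iK$ in $L$ is a parity subgroup. Similarly, the stabiliser of $x_i$ contains a maximal torus of $M$. So $Mx_i$ is closed, and hence contains $y_i$.

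The orbit $Ly$ is closed. Otherwise, Kempf's theorem [K, Theorem 4.2] gives a rational cocharacter $\mu$ of $L$ for which $\lim\mu(t)y$ exists and lies outside $Ly$. Then $\mu$ is not central in $L$, and $j\lambda+\mu$ contradicts the choice of $\lambda$ for large $j$.

*Step 2. We have $ya\in Ly$.*

Since $F$ fixes $n_iK$, it stabilises $Ly_i$, and so $y_ia=F(y_i)\in Ly_i$. Hence $n_iKa=m_in_iK$ for some $m_i\in N_L(T)$. This is a relation in the Weyl group, so we may take $m_i$ defined over $\mathbb Z$, and the relation then also holds over $\mathbb C$.

The $L$-orbits on $Ly_1\times Ly_2$ correspond to the double cosets $K_1gK_2$ in $L$, via the pairs $(n_1K,gn_2K)$. Closed orbits correspond to closed double cosets, and $a$ acts by $g\mapsto m_1^{-1}gm_2$.

By Lemma 4.1, this map fixes every $(K_1\times K_2)$-invariant function on $L$ over $\mathbb C$, and hence over $\mathbb Z$. By Seshadri's theorem [Se, Theorem 3], the invariants over $\mathbb Z$ separate closed orbits in every characteristic. Thus $ya\in Ly$.

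*Step 3. A dimension count.*

Let $U$ be the unipotent radical of the parabolic subgroup of $M$ attached to $\lambda$. A point whose limit lies in its own $M$-orbit is $U$-conjugate to that limit [BMRT, Theorem 3.3], so $x_i\in Uy_i$. Hence the irreducible set
$$Y=M(Uy_1\times Uy_2)$$
contains $x$. By Step 2 it also contains $xa$.

Put $d_i=\dim My_i$ and $e_i=\dim Ly_i$. Then $\dim Uy_i=(d_i-e_i)/2$, and Lemma 2.3 gives $\dim Ly\le(\dim L-r+e_1+e_2)/2$. Since $L(Uy_1\times Uy_2)$ is $LU$-stable,
$$\dim Y\le\dim U+\dim Ly+\sum_i\dim Uy_i\le\tfrac12(\dim M-r+d_1+d_2).$$

The number $d_i$ counts the roots of $M$ outside a parity subgroup. It is therefore the dimension of the $(-1)$-eigenspace of an automorphism of order at most $2$ of the complex Lie algebra of the derived group $M'$. So $d_i\le(\dim M'+{\rm rank}\,M')/2$, and
$$\dim Y\le\dim M'\le\dim M-\dim S=\dim Mx .$$
Both $Mx$ and $Mxa$ are thus dense in $Y$, so they coincide. ∎

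**Theorem 4.3.** *Let $q$ be even and let $m\ge4$ be even.*

1. *Any two nondegenerate minus type $m$-subspaces of a plus type $2m$-space $V$ are both fixed by some nontrivial element of $\Omega(V)$.*
2. *We have $b(G,H)\ge3$ in rows 8, 9 and 12 of Table 1.*

*Proof.* First suppose $F$ is untwisted. The group $H$ is the stabiliser in $G$ of a set $x_1A$, where $F(x_1)=x_1a$. Here $a\ne1$, since $H$ is not of the split type ${\rm O}_m^+(q)\wr S_2$ or ${\rm L}_8(q).2$. Given $g\in G$, put $x_2=gx_1$ and
$$B=\{u\in\bar G:ux_i\in x_i\langle a\rangle\text{ for }i=1,2\}.$$
This group is $F$-stable, and its action on $x_1\langle a\rangle$ gives an $F$-invariant homomorphism $\chi:B\to\langle a\rangle$.

Suppose $B^F=1$. Then $B^0$ is a split torus, so $\chi$ is surjective by Proposition 4.2. By the Lang–Steinberg theorem, $F$ acts without nontrivial fixed points on the finite group $B/B^0$. It then does so on every $F$-invariant quotient, which contradicts the surjectivity of $\chi$.

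Hence $1\ne B^F\le H\cap gHg^{-1}$. In row 8, $a$ is the nontrivial element of $A$ that preserves the two summands. So $B$ fixes all four $m$-spaces, and we obtain the first part.

Finally, consider row 9 with $\varepsilon=-$. Over $\mathbb F_{q^2}$, the subgroups $H$ and $gHg^{-1}$ each determine a decomposition of a plus type space into two minus type $m$-spaces. Let $B$ be the subgroup of $\bar G$ fixing all four summands. Let $\chi$ be the Dickson invariant on either summand of the first decomposition. Both $B$ and $\chi$ are $F$-invariant. If $B^F=1$, then Proposition 4.2 applied to $F^2$ shows that $\chi$ is surjective, and we reach the same contradiction. ∎

### 4.2. Constructions

For $\lambda\in k$, put
$$e=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad g_\lambda=\begin{pmatrix}1&1\\ \lambda&1+\lambda\end{pmatrix},\qquad e_\lambda=g_\lambda^{-1}eg_\lambda .$$
Then $(e+e_\lambda)^2=\lambda I$. The *configuration of $\lambda$* consists of the unordered pair of eigenlines of $e$ and that of $e_\lambda$. Up to isomorphism, it determines $\lambda$ modulo $\mathbb F_2$. Let $R_\lambda\le{\rm SL}_2(k)$ be the subgroup preserving both pairs. Then
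$$R_0=1,\qquad C_{R_\lambda}(e)=1\quad(\lambda\notin\mathbb F_2).\tag{2}$$
Indeed, for $\lambda=0$ the pairs share exactly one line, so $R_0$ fixes three lines. An element of $C_{R_\lambda}(e)$ cannot send $e_\lambda$ to $e_\lambda+I$, as this would change $(e+e_\lambda)^2$. So for $\lambda\notin\mathbb F_2$ it fixes four lines.

Let $E$ be a finite extension of $\mathbb F_q$. Give $E^2\otimes E^2$ the plus type quadratic form with isometry group ${\rm SL}_2(E)\wr S_2$. For $\lambda\in E$, put
$$h=e\otimes1+1\otimes e,\qquad h'=e_0\otimes1+1\otimes e_\lambda,\qquad z=(h+h')^2=\lambda I.$$
Each of $h,h'$ is an idempotent whose eigenspaces are perpendicular hyperbolic planes, and they are conjugate under $(g_0,g_\lambda)$. We define three kinds of *block* over $\mathbb F_q$.

- **Type I.** Take $\lambda\notin\mathbb F_2$ and $E=\mathbb F_q(\lambda)$, and compose the form with the trace to $\mathbb F_q$. The space and both eigenspaces of $h$ have plus type.
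- **Type II$^+$.** Take $E=\mathbb F_q$ and $\lambda=0$.
- **Type II$^-$.** Take $E=\mathbb F_{q^2}$ and $\lambda=0$, and pass to the fixed points of the semilinear map $v\otimes w\mapsto\bar w\otimes\bar v$. This is a minus type $4$-space preserved by $h$, $h'$ and $(g_0,g_0)$. The eigenspaces of $h$ have opposite types.

Below, $\Omega$ denotes the kernel of the Dickson invariant.

**Lemma 4.4.** *Let $u$ be an isometry of a block such that $u$ commutes with $z$, $h^u\in h+\mathbb F_2I$ and $h'^u\in h'+\mathbb F_2I$.*

1. *In type I we have $u\in\Omega$, and $u=1$ if $h^u=h$.*
2. *In type II$^\pm$ we have $u=1$ if $u\in\Omega$.*

*Proof.* In type I, $u$ is $E$-linear and so lies in ${\rm SL}_2(E)\wr S_2$. It cannot interchange the tensor factors, because their configurations are not isomorphic. Thus $u\in R_0\times R_\lambda$. In type II$^\pm$, if $u\in\Omega$ then $u\in R_0\times R_0$. Now apply (2). ∎

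**Proposition 4.5.** *Let $G=\Omega_{2m}^\varepsilon(q)$, where $q$ and $m\ge4$ are even and $(m,q)\ne(4,2)$. If $H$ has type ${\rm O}_m^+(q)\wr S_2$ or ${\rm O}_m^+(q)\times{\rm O}_m^-(q)$, then $b(G,H)=2$.*

*Proof.* Write $V=V_1\perp V_2$, where $V_1$ has type II$^\varepsilon$ and $V_2$ has type I and dimension $2m-4$. The eigenspace decompositions of $h$ and $h'$ are two points of $G/H$. Suppose $u\in G$ fixes both.

Then $z^u\in\{z,z+I\}$. Since $0$ is an eigenvalue of $z$ and $1$ is not, $u$ commutes with $z$ and preserves $V_1$ and $V_2$. By Lemma 4.4, its restriction to $V_2$ lies in $\Omega$. Hence so does its restriction to $V_1$, which is therefore trivial. This forces $h^u=h$, and so $u$ is trivial on $V_2$ as well. ∎

**Proposition 4.6.** *Let $q\ge32$ be even. Then $b(G,H)=2$ for each of the pairs*
$$(E_8(q),\Omega_{16}^+(q)),\quad(E_7(q),{\rm L}_8(q).2),\quad(G_2(q),{\rm L}_2(q)^2),\quad({}^3D_4(q),{\rm L}_2(q^3)\times{\rm L}_2(q)).$$

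*Proof.* Here $\bar G$ is again adjoint, and $T$ is a maximally split $F$-stable maximal torus. Choose mutually orthogonal roots $\alpha_1,\dots,\alpha_r$. For ${}^3D_4$, take the three outer simple roots and the highest root. Let $M=M_1\cdots M_r$ be the product of the corresponding commuting subgroups ${\rm SL}_2(k)$.

The *support* of a root $\beta\ne\pm\alpha_i$ is the set of $j$ with $\langle\beta,\alpha_j^\vee\rangle$ odd. The standard descriptions of these root systems give the second and third columns below. The last column defines a set $I$ of indices.

| $\bar G$ | Supports | $N_{\bar G}(M)/M$ | $I$ |
|---|---|---|---|
| $E_8$ | the planes of ${\rm AG}_3(2)$ | ${\rm AGL}_3(2)$ | four affinely independent points |
| $E_7$ | the complements of lines in ${\rm PG}_2(2)$ | ${\rm GL}_3(2)$ | three non-collinear points |
| $D_4$ | all four indices | $2^2$, acting regularly | the index of the highest root |
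| $G_2$ | both indices | $1$ | either index |

In each case:

- (i) $I$ meets every support;
- (ii) only the identity of $N_{\bar G}(M)/M$ fixes $I$ pointwise;
- (iii) no nonempty subset of $I$ meets every support in an even number of points.

Every relation among the $\alpha_i$ modulo $2\mathbb Z\Phi$ has an even number of terms. So there is a homomorphism $\pi:\mathbb Z\Phi\to\mathbb F_2$ with $\pi(\alpha_i)=1$ for all $i$. For ${}^3D_4$ take the height modulo $2$. Exactly half of the roots with a given support lie in $\ker\pi$, so $K_\pi$ has type $D_8$, $A_7$, $A_1^4$ or $A_1\tilde A_1$, in the order of the table. Define $h\in{\rm Lie}(T)$ by $\alpha(h)=\pi(\alpha)$. We may then take $H=C_G(h)$.

Put $\lambda_i=0$ for $i\notin I$. For $i\in I$ choose $\lambda_i\in\mathbb F_q$ so that these elements, together with $1$, are linearly independent over $\mathbb F_2$. Let $g=(g_{\lambda_1},\dots,g_{\lambda_r})\in M\cap G$. The calculation in ${\rm SL}_2$ above gives
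$$z:=(h+h^g)^{[2]}=\sum_{i\in I}\lambda_i\,d\alpha_i^\vee(1).$$
By (i), the only roots vanishing on $z$ are the $\pm\alpha_i$, so $C_{\bar G}(z)^0=M$.

Let $u\in H\cap H^g$. Then $u$ fixes $z$, so it normalises $M$ and permutes the configurations in the factors. It therefore fixes every $i\in I$, and (ii) gives $u\in M$. Thus $u=(u_i)$ with $u_i\in R_{\lambda_i}$, and $u_i=1$ for $i\notin I$.

The image of $u$ in the Weyl group is the product of the reflections in the $\alpha_i$ for $i$ in some subset $J$ of $I$. Since $u$ fixes $h$, the set $J$ meets every support evenly. So $J=\emptyset$ by (iii), and $u=1$ by (2). ∎

## 5. Classical groups

Let $G$ be a large classical group with natural module $V$ of dimension $n$. Its geometric maximal subgroups are listed in [KL, Tables 3.5.A–F], and in [BHR] for small $n$.

By [BGS2] (see [BW, Theorem 1(iv)]), we have $b(G,H)=2$ for $H\in\mathcal S$, with three exceptions:

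- $G_2(q)$ in $\Omega_7(q)$ or ${\rm Sp}_6(q)$, where $|H|^2>|G|$;
- ${}^2B_2(q)<{\rm Sp}_4(q)$, which is in row 2;
- triality images of geometric subgroups of ${\rm P\Omega}_8^+(q)$.

So we may assume $H$ is geometric. Row 2 has been handled in Proposition 2.4.

**Proposition 5.1.** *Suppose $H$ lies in $\mathcal C_4\cup\mathcal C_6\cup\mathcal C_7$, or in $\mathcal C_2$ with at least three summands, or in $\mathcal C_3\cup\mathcal C_5$ with a field extension of odd degree. Then $b(G,H)=2$, unless $(G,H)$ is in row 6, or $G={\rm P\Omega}_8^+(q)$ and $H$ has type ${\rm Sp}_2(q)\otimes{\rm Sp}_4(q)$.*

The last subgroup is a triality image of $N_3$.

*Proof.* First assume $n$ is bounded. The subgroups in $\mathcal C_6$ and those of type ${\rm O}_1(q)\wr S_n$ have bounded order, and $\mathcal C_5$ is covered by Proposition 2.4.

Otherwise $H$ lies in the stabiliser $\bar H$ of a tensor decomposition of $V\otimes k$, or of a decomposition into at least three summands. The group $\bar H$ is positive-dimensional and irreducible. Under the maximality conditions in [KL, BHR], it preserves no additional form and no decomposition into two summands. For $n\le8$, it lies in one of the subgroups in Theorem 2.1(2) only in the two stated cases. So Theorem 2.1 and Lemma 2.2 apply to a maximal closed overgroup of $\bar H$.

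Now let $n$ be large. We show that $\widehat{\mathcal Q}_2\to0$ as $n\to\infty$, uniformly in $q$. Put $\delta=1$ for linear and unitary groups, and $\delta=1/2$ otherwise. For an invertible matrix $x$, let $\nu(x)$ be the codimension of its largest eigenspace over $k$, and let $c(x)$ be the dimension of its class in the general linear group. If $x\in G$ has prime order and $s=\nu(x)$, the class size estimates in [B1, Section 3] give
$$|x^G|=q^{\delta c(x)+O(n)},\qquad c(x)\ge ns,\qquad|x^G|\ge q^{2\delta s(n-s)-O(s)}\ \text{ if }s\le n/10.\tag{3}$$

For $H\in\mathcal C_6\cup\mathcal C_7$ we have $|H|=q^{O(n)}$, and $\nu(x)\gg\sqrt n$ for all $x\in H$ of prime order [B1]. The result follows at once from (3). For the other collections we split the sum according to $s$.

*Case 1. $s\le n/10$.*

Here $x$ has a unique lift to an isometry $\hat x$ with ${\rm rank}(\hat x-1)=s$. An $m$-space of the relevant type has at most $q^{2\delta sm+O(s)}$ such isometries. For linear groups this is clear. Otherwise $\hat x-1$ is determined by its image $W$ and a linear map $V/W^\perp\to W$.

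We claim that $H$ has at most $q^{2\delta sn/3+O(s\log n)}$ elements of prime order with $\nu(x)=s$.

- In $\mathcal C_5$, apply the count over the subfield.
- In $\mathcal C_3$, of degree $t\ge3$, the lift is linear over the extension field, since otherwise $s\ge n/2$. Apply the count with $(q^t,n/t,s/t)$ in place of $(q,m,s)$.
- In $\mathcal C_2$, the summands have dimension $m\le n/3$. There are $n^{O(s)}$ choices for the induced permutation and for the ranks on the fixed summands. A cycle of length $\ell$ contributes $(\ell-1)m$ to $s$ and has at most $q^{(\ell-1)(2\delta m^2+O(m))}$ possible actions. The total is at most $q^{2\delta sm}n^{O(s)}q^{O(s)}$.
- In $\mathcal C_4$, write $\hat x=x_1\otimes x_2$ with dimensions $2\le n_1\le n_2$. Then $\nu(x_1)\le s/n_2$ and $\nu(x_2)\le s/n_1$ by [LSh1, Lemma 3.7]. The total is at most $q^{2\delta sn/4+O(s)}$.

By (3), these elements contribute at most $\sum_{s\ge1}q^{-7\delta sn/15+O(s\log n)}$ to $\widehat{\mathcal Q}_2$, which tends to $0$.

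*Case 2. $s>n/10$.*

The group $H$ has $q^{O(n\log n)}$ conjugacy classes. So it suffices to prove
$$|x^H|\le q^{\delta c(x)/3+O(n\log n)},\tag{4}$$
since the contribution is then at most $q^{-\delta n^2/30+O(n\log n)}$. In $\mathcal C_5$, this is (3) over the subfield.

Let $v(x)$ be the vector with entries $\dim\ker(x-\mu)^i-\dim\ker(x-\mu)^{i-1}$, for $\mu\in k$ and $i\ge1$. It is additive on direct sums, and $\|v(x)\|^2$ is the dimension of the centraliser of $x$ in the general linear group.

In $\mathcal C_2$ and $\mathcal C_3$, the element $x$ permutes $t\ge3$ summands of $V\otimes k$, each of dimension $m$. Suppose it has $j$ cycles of prime length $\ell$, and acts as $x_1,x_2,\dots$ on the fixed summands. Then $|x^H|\le q^{\delta f+O(n\log n)}$, where
$$f=j(\ell-1)m^2+\sum_ic(x_i).$$
Each cycle contributes to $v(x)$ a vector of squared length $\ell m^2$, which we split into $\ell$ equal parts. This writes $v(x)$ as a sum of $t$ vectors whose squared lengths add up to $tm^2-f$. The Cauchy–Schwarz inequality gives $c(x)\ge tf$, and (4) follows.

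In $\mathcal C_4$ we have $|x^H|\le q^{\delta c(x_2)+O(n)}$. The closure of the class of $x_1\otimes x_2$ contains a direct sum of $n_1$ scalar multiples of $x_2$. The same inequality gives $c(x)\ge n_1^2c(x_2)\ge4c(x_2)$, so (4) holds here too. ∎

### 5.1. Linear and unitary groups

**Proposition 5.2.** *We have $b(G,H)\ge3$ in rows 4 and 5.*

*Proof.* Here $H$ is the stabiliser of a decomposition of $k^n$ into two summands. Suppose $H\cap H^g=1$. Let $D\le{\rm GL}_n(k)$ be the subgroup fixing all four summands of the two decompositions. It is $F$-stable, and it is connected because it is the unit group of an algebra. Lemma 2.3 gives $\dim D\ge\lceil n/2\rceil\ge2$.

On the other hand, $|D^F|\le(q+1)d$ and $D^F$ has no element of order $p$. So $D$ is a torus, and (1) forces $q=2$ with $n$ large.

The algebra is thus a product of $\dim D$ copies of $k$. Accordingly, $k^n$ with its four subspaces is a direct sum of at least $n/2$ pairwise non-isomorphic indecomposable systems. The map $F$ permutes them, and an orbit of length $j$ contributes a factor $2^j-\varepsilon^j$ to $|D^F|$.

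If $\varepsilon=-$, this contradicts $|D^F|\le9$. If $\varepsilon=+$, then $D^F=1$, so each summand is defined over $\mathbb F_2$ and its four subspaces are defined over $\mathbb F_4$. At least $n/4$ summands have dimension at most $3$. This is impossible, since there are only boundedly many such systems over $\mathbb F_4$. ∎

The dihedral subgroups of ${\rm L}_2(q)$ are covered by [BT2, Theorem 1]. Type ${\rm O}_n$ is maximal only for $q$ odd, and Theorem 3.2 applies. Type ${\rm Sp}_n$ has $|H|^2>|G|$, and type ${\rm GU}_n(q^{1/2})$ is in row 2. This proves Theorem 1 for linear and unitary groups.

### 5.2. Symplectic groups

The types $N_m$, ${\rm Sp}_{n/2}(q)\wr S_2$, ${\rm Sp}_{n/2}(q^2)$ and ${\rm O}_n^\pm(q)$ satisfy $|H|^2\gg q^{n/2}|G|$. The types ${\rm GL}_{n/2}^\pm(q)$ are maximal only for $q$ odd, and Theorem 3.2 applies.

Any two conjugates of ${\rm Sp}_2\wr S_3$ in ${\rm Sp}_6(k)$ have infinite intersection [BGS3, Theorem 5]. So Lemma 2.2 gives $b(G,H)\ge3$ in row 6. This proves Theorem 1 for symplectic groups.

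### 5.3. Orthogonal groups

We have $|H|^2>|G|$ for the types ${\rm GL}_{n/2}^\pm(q)$ and for the stabiliser of a nonsingular $1$-space.

Suppose $H$ stabilises an orthogonal decomposition of $V\otimes k$ into two nondegenerate spaces whose dimensions differ by at most $1$. For $q$ odd we apply Theorem 3.2. For $q$ even we apply Theorem 4.3 and Proposition 4.5. The following result handles the remaining subgroups.

**Proposition 5.3.** *Let $H=N_m$ with $n\ge2m+2$. Then $b(G,H)=2$ if and only if (a) or (b) holds.*

*Proof.* Suppose the $m$-spaces $U,W$ form a base, and put $P=(U+W)^\perp$. Suppose $P$ contains a singular vector $u\ne0$ and a vector $v\in u^\perp\setminus\langle u\rangle$. The associated Siegel transformation is then a nontrivial element of $G$ fixing $U+W$ pointwise. So there is no such pair, which forces $P$ to be a nondegenerate $2$-space and $n=2m+2$. Moreover $\Omega(P)=1$, so $P$ is hyperbolic and $q\le3$.

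Thus $V=P\perp V'$, where $V'=U\oplus W$ has type $\varepsilon$. Let $S$ be the stabiliser of $U$ and $W$ in ${\rm O}(V')$. For $q\le3$ the map ${\rm O}(P)\to{\rm O}(V)/\Omega(V)$ is an isomorphism, so the stabiliser of $U$ and $W$ in $\Omega(V)$ is isomorphic to $S$. Hence a pair in this position is a base if and only if
$$|S|=|Z(\Omega(V))|.\tag{5}$$

*Case 1. $q=3$.*

Since $-1\in S$, condition (5) requires $-1\in\Omega(V)$, that is, $\varepsilon=(-1)^{m+1}$.

Conversely, assume this holds. Then $V'$ has nonsquare discriminant, and $m$ is odd if $\varepsilon=+$. A cyclic torus $C<{\rm SO}(V')$ of order $3^m-\varepsilon$ contains an element $y$ of odd prime order with distinct eigenvalues, none equal to $\pm1$. Its centraliser in ${\rm O}(V')$ is $C$.

Let $\tau\in{\rm O}(V')$ be an involution inverting $C$. Its eigenspaces have dimension $m$ and different discriminants, so we may take one of them as $U$. Put $W=U^y$. Since $\tau\tau^y=y^2$, we have $U\cap W=0$ and $S=C_C(\tau)=\{\pm1\}$. So (5) holds.

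*Case 2. $q=2$.*

Here $m$ is even and (5) says that $S=1$. Suppose $\varepsilon=+$. If $U$ has minus type, then $S\ne1$ by Theorem 4.3(1). For plus type, take $V'$ to be a block of type I, with $U$ and $W$ the images of $h$ and $h'$. Then $U\cap W=0$ because $z$ is invertible, and $S=1$ by Lemma 4.4.

Finally, suppose $\varepsilon=-$ and $S=1$. Let $h,h'$ be the orthogonal projections of $V'$ onto $U,W$. The kernel of $h+h'$ is $(U\cap W)\oplus(U^\perp\cap W^\perp)=0$, with perpendicular spaces taken in $V'$.

Adjoin a block $V_1$ of type II$^-$. Choose corresponding eigenspaces $U_1,W_1$ of its two idempotents so that $U\perp U_1$ and $W\perp W_1$ have minus type. The space $V'\perp V_1$ has plus type, so by Theorem 4.3(1) some $1\ne u\in\Omega(V'\perp V_1)$ fixes both subspaces.

The square of the sum of their projections is invertible on $V'$ and zero on $V_1$, so $u$ preserves $V'$ and $V_1$. It is trivial on $V'$ because $S=1$. It is then trivial on $V_1$ by Lemma 4.4, a contradiction. ∎

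This completes the proof of Theorem 1 for classical groups.

## 6. Exceptional groups

Let $G$ be an exceptional group with $q$ large. By [LS1, Theorem 8], a non-parabolic maximal subgroup $H$ has bounded order, or is as in Proposition 2.4, or equals $G\cap\bar H$ for a positive-dimensional $F$-stable reductive subgroup $\bar H$. Only the last case remains. By [BT2, Theorem 1], we may also assume that $\bar H^0$ is not a maximal torus.

Lower bounds on class sizes are taken from [BT1, Proposition 2.11]. We also use [LLS, Proposition 1.13]: a long root element of $\bar G$ lying in a connected semisimple subgroup is a root element of one of its simple factors.

**Proposition 6.1.** *Theorem 1 holds for $E_8(q)$, $E_7(q)$, $E_6^\varepsilon(q)$, $F_4(q)$ and $G_2(q)$.*

*Proof.* If $2\dim\bar H>\dim\bar G$ then $|H|^2>|G|$. This includes type $D_5T_1$ in ${}^2E_6(q)$. In all other cases $\bar H$ is maximal in $\bar G$, by the lists in [LSS, LS2]. By Theorem 2.1 and Lemma 2.2, we need only consider the seven pairs displayed in Theorem 2.1(3).

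For $(E_6,A_1A_5)$, Lemma 2.3 shows that two conjugates of $\bar H$ meet in dimension at least $(76-78+6)/2=2$, in every characteristic. Thus $b(G,H)\ge3$.

For $(E_8,F_4)$ with $p=3$, the group $H$ contains $O(q^{22})$ long root elements of $G$, whose class has size greater than $q^{58}$. It contains $O(q^{36})$ further elements of order $3$, in classes of size greater than $q^{92}$. All other nontrivial classes of prime order have size greater than $q^{112}$, while $|H|=O(q^{52})$. So $\widehat{\mathcal Q}_2\to0$.

For $p$ odd, the other five pairs are covered by Theorem 3.2. For $p=2$, the subgroups $C_4$ and $A_1C_3$ are not maximal, and the remaining three are covered by Theorem 4.3 and Proposition 4.6. ∎

**Proposition 6.2.** *Theorem 1 holds for $G={}^3D_4(q)$.*

*Proof.* By [Kl1], $\bar H^0$ is $A_1^4$, $G_2$, $A_2$ or $A_2T_2$. The first case is covered by Theorem 3.2 and Proposition 4.6.

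The group $G_2$ has codimension $7$ in $B_3$, and two conjugates of $B_3$ in $D_4$ meet in dimension at least $15$. So two conjugates of $G_2$ meet in dimension at least $1$, and $b(G,H)\ge3$.

In the last two cases $|H|=O(q^{10})$. There are $O(q^4)$ long root elements in $H$. Indeed, when $p=2$ an involution outside $A_2T_2$ inverts $T_2$, so it has four Jordan blocks of size $2$ on the natural module and is not a long root element.

There are $O(q^7)$ other unipotent elements and involutions, in classes of size $\gg q^{16}$. Every other class of prime order has size $\gg q^{18}$ and meets $H$ in $O(q^6)$ elements. Therefore
$$\widehat{\mathcal Q}_2=O(q^{8-10}+q^{14-16}+q^{10+6-18})\to0.\qquad∎$$

**Proposition 6.3.** *Theorem 1 holds for the Suzuki and Ree groups.*

*Proof.* For ${}^2B_2(q)$ no subgroups remain [Su]. For ${}^2G_2(q)$ only the involution centraliser remains [Kl2], and Theorem 3.2 applies. For ${}^2F_4(q)$, by [M] we must consider
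$${\rm SU}_3(q).2,\qquad{\rm PGU}_3(q).2,\qquad{}^2B_2(q)\wr S_2,\qquad{\rm Sp}_4(q).2.$$

The two classes of involutions in $G$ have sizes of order $q^{11}$ and $q^{14}$, and the larger lies in the $\bar G$-class $A_1\tilde A_1$. The group $H$ has $O(q^5)$ involutions, apart from a further $O(q^6)$ in the last two cases.

These further involutions lie in $\bar H^0=B_2B_2$, with both components in the dense class of involutions. The closure of their class contains the product of a long root element in one factor and a short root element in the other. So they lie in $A_1\tilde A_1$.

Each semisimple class meets $H$ in $O(q^8)$ elements. There are $O(q)$ nontrivial non-regular semisimple classes, of size $\gg q^{18}$, and $O(q^2)$ regular ones, of size $\gg q^{24}$. Hence $\widehat{\mathcal Q}_2=O(q^{-1})$. ∎

This completes the proof of Theorem 1.

*Proof of Corollary 2.* Consider a row of Table 1 other than row 3. As $|G|\to\infty$, every limit point of $\log|H|/\log|G|$ exceeds $3/7$, except in row 6 and in rows 8 and 9 with $m=4$. In those cases the limit is $3/7$, so the exponent cannot be increased. They also satisfy $|H|\ge(3/2+o(1))|G|^{3/7}$, so they are excluded by the hypothesis. ∎

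*Proof of Corollary 3.* In large rank, $b(G,H)\le3$ by [LSh2, Theorem 1.11]. Suppose the rank is bounded and $b(G,H)\ge3$. Row 2 is covered by Proposition 2.4.

Apart from row 10, the other subgroups found above arise from subgroups $\bar H$ listed in [BGS3, Theorems 5 and 7]. For the five types in the statement, any three conjugates of $\bar H$ have infinite intersection, and four generic conjugates intersect trivially. In the other cases three generic conjugates intersect trivially. Now apply Lemma 2.2.

In row 10, $H$ has $O(q^6)$ long root elements. The other elements of prime order that are not regular in $G_2$ lie in $O(q)$ classes of $G$. Each such class has size $\gg q^{16}$ and contains $O(q^{10})$ of them. Regular elements of prime order in $G_2$ are regular in $D_4$. So
$$\widehat{\mathcal Q}_3=O(q^{18-20}+q^{1+30-32}+q^{2+36-48})\to0.\qquad∎$$

## References

[BMRT] M. Bate, B. Martin, G. Röhrle and R. Tange, *Closed orbits and uniform S-instability in geometric invariant theory*, Trans. Amer. Math. Soc. 365 (2013).

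[BFM] A. Borel, R. Friedman and J.W. Morgan, *Almost commuting elements in compact Lie groups*, Mem. Amer. Math. Soc. 157 (2002).

[BHR] J.N. Bray, D.F. Holt and C.M. Roney-Dougal, *The maximal subgroups of the low-dimensional finite classical groups*, Cambridge University Press, 2013.

[B1] T.C. Burness, *Fixed point ratios in actions of finite classical groups, II*, J. Algebra 309 (2007).

[B2] T.C. Burness, *Base sizes for primitive groups with soluble stabilisers*, Algebra Number Theory 15 (2021).

[BGS1] T.C. Burness, R.M. Guralnick and J. Saxl, *On base sizes for symmetric groups*, Bull. Lond. Math. Soc. 43 (2011).

[BGS2] T.C. Burness, R.M. Guralnick and J. Saxl, *Base sizes for $\mathcal S$-actions of finite classical groups*, Israel J. Math. 199 (2014).

[BGS3] T.C. Burness, R.M. Guralnick and J. Saxl, *On base sizes for algebraic groups*, J. Eur. Math. Soc. 19 (2017).

[BT1] T.C. Burness and A.R. Thomas, *The classification of extremely primitive groups*, Int. Math. Res. Not. (2022).

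[BT2] T.C. Burness and A.R. Thomas, *Normalisers of maximal tori and a conjecture of Vdovin*, J. Algebra 619 (2023).

[BW] T.C. Burness and L. Wang, *On the regularity of irreducible subgroups of finite classical groups*, arXiv:2607.03307.

[CST] D.A. Craven, D.I. Stewart and A.R. Thomas, *A new maximal subgroup of $E_8$ in characteristic 3*, Proc. Amer. Math. Soc. 150 (2022).

[J] J.P. James, *Two point stabilisers of partition actions of linear groups*, J. Algebra 297 (2006).

[K] G.R. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).

[Kl1] P.B. Kleidman, *The maximal subgroups of the Steinberg triality groups ${}^3D_4(q)$ and of their automorphism groups*, J. Algebra 115 (1988).

[Kl2] P.B. Kleidman, *The maximal subgroups of the Chevalley groups $G_2(q)$ with $q$ odd, the Ree groups ${}^2G_2(q)$, and their automorphism groups*, J. Algebra 117 (1988).

[KL] P.B. Kleidman and M.W. Liebeck, *The subgroup structure of the finite classical groups*, Cambridge University Press, 1990.

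[LLS] R. Lawther, M.W. Liebeck and G.M. Seitz, *Fixed point spaces in actions of exceptional algebraic groups*, Pacific J. Math. 205 (2002).

[LSS] M.W. Liebeck, J. Saxl and G.M. Seitz, *Subgroups of maximal rank in finite exceptional groups of Lie type*, Proc. Lond. Math. Soc. 65 (1992).

[LS1] M.W. Liebeck and G.M. Seitz, *A survey of maximal subgroups of exceptional groups of Lie type*, in Groups, combinatorics and geometry (Durham, 2001), World Scientific, 2003.

[LS2] M.W. Liebeck and G.M. Seitz, *The maximal subgroups of positive dimension in exceptional algebraic groups*, Mem. Amer. Math. Soc. 169 (2004).

[LSh1] M.W. Liebeck and A. Shalev, *Simple groups, permutation groups, and probability*, J. Amer. Math. Soc. 12 (1999).

[LSh2] M.W. Liebeck and A. Shalev, *Character degrees and random walks in finite groups of Lie type*, Proc. Lond. Math. Soc. 90 (2005).

[M] G. Malle, *The maximal subgroups of ${}^2F_4(q^2)$*, J. Algebra 139 (1991).

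[MS] J. Morris and P. Spiga, *On the base size of the symmetric and the alternating group acting on partitions*, J. Algebra 587 (2021).

[Se] C.S. Seshadri, *Geometric reductivity over arbitrary base*, Adv. Math. 26 (1977).

[St] R. Steinberg, *Endomorphisms of linear algebraic groups*, Mem. Amer. Math. Soc. 80 (1968).

[Su] M. Suzuki, *On a class of doubly transitive groups*, Ann. of Math. 75 (1962).
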